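\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\nr}[1]{\Vert #1\Vert}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
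\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\sF}{\mathsf F}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sU}{\mathsf U}
\newcommand{\ini}{\mathrm{in}}

\title{Sharp well-posedness for thick spray equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Sobolev exponents for which the thick spray equations are locally well-posed. This system couples a Vlasov equation to the barotropic compressible Navier--Stokes equations through the pressure gradient and the volume fraction. We take the distribution function in a weighted space $H^\sigma$, and the mass and velocity of the fluid in $H^s$. If $\sigma>(d+3)/2$ and $s=\sigma+1/2$, we prove existence, uniqueness and continuous dependence, without loss of derivatives, for every smooth pressure law and all data satisfying the optimal Penrose condition. This improves a theorem of Ertzbischoff and Han-Kwan. When the pressure is increasing, none of the three conditions can be relaxed: outside the stable set, or for any other exponents $\sigma,s>d/2$, a generic datum has no solution with the same regularity.
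\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{System and notations}
We study the Cauchy problem on $\T^d\times\R^d$, $d\geq1$, for the thick spray equations
\begin{equation}\label{TS}\tag{TS}
\left\{\begin{aligned}
\pa_tf+v\cdot\na_xf+\dv_v\big[(u-v-\na p(\varrho))f\big]&=0,\\
\pa_t(\alpha\varrho)+\dv(\alpha\varrho u)&=0,\\
\pa_t(\alpha\varrho u)+\dv(\alpha\varrho u\otimes u)+\alpha\na p(\varrho)-\cL u&=j_f-\rho_fu .
\end{aligned}\right.
\end{equation}
Here $f(t,x,v)$ is the distribution of the droplets, $\varrho(t,x)$ and $u(t,x)$ are the density and velocity of the gas, and
\[
\rho_f=\int_{\R^d}f\,dv,\qquad j_f=\int_{\R^d}vf\,dv,\qquad \alpha=1-\rho_f,\qquad \cL=\Delta+\na\dv .
\]
The pressure law $p$ is smooth on $(0,\infty)$. The torus $\T^d=\R^d/(2\pi\Z)^d$ carries the normalized Lebesgue measure, and derivatives without subscript act on $x$.

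The model goes back to O'Rourke \cite{OR}. Because of the volume fraction $\alpha$, the force on the droplets contains $\na\rho_f$, and energy estimates lose derivatives. Ertzbischoff and Han-Kwan \cite{EHK} overcame this loss for very regular data satisfying a Penrose condition. Our aim is to find the exact stability condition and the exact regularity under which the system is well-posed.

We take as unknown $U=(f,m,u)$, where $m=\alpha\varrho$ is the mass of gas per unit volume. Thus $\varrho=m/(1-\rho_f)$, and the pressure $P=p(\varrho)$ satisfies
\begin{equation}\label{bc}
\na P=c\,\na\rho_f+b\,\na m,\qquad c=\frac{\varrho p'(\varrho)}{\alpha},\qquad b=\frac{p'(\varrho)}{\alpha}.
\end{equation}
With
\[
E=u-\na P,\qquad \Gamma=-u\cdot\na u-\varrho^{-1}\na P+m^{-1}(j_f-\rho_fu),
\]
the system becomes
\begin{equation}\label{S0}
\pa_tf+v\cdot\na_xf+\dv_v[(E-v)f]=0,\qquad \pa_tm+\dv(mu)=0,\qquad \pa_tu-m^{-1}\cL u=\Gamma .
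\end{equation}

\subsection{Assumptions and main results}
We fix a weight exponent $r>d/2+1$, and write $L^p_TY$ for $L^p(0,T;Y)$.

\begin{defi}
Let $\nr f_{\cH^\sigma_r}=\nr{\jb v^rf}_{H^\sigma(\T^d\times\R^d)}$ and
\[
X^{\sigma,s}=\cH^\sigma_r\times H^s\times H^s,\qquad X^\sigma=X^{\sigma,\sigma+1/2}.
\]
For $\sigma,s>d/2$, the phase space $\cO^{\sigma,s}$ is the set of $U\in X^{\sigma,s}$ with $f\geq0$, $m>0$ and $\alpha>0$. A \emph{solution of class $(\sigma,s)$} on $[0,T]$ is a distributional solution of \eqref{S0} such that, for some $K$,
\[
\nr U_{L^\infty_TX^{\sigma,s}}+\nr u_{L^2_TH^{s+1}}\leq K,\qquad m\geq1/K,\qquad\alpha\geq1/K .
\]
We then say that it is \emph{$K$-bounded}. We also set
\[
\nr U_{\cX^\sigma_T}=\nr U_{L^\infty_TX^\sigma}+\nr u_{L^2_TH^{\sigma+3/2}}+\nr{\rho_f}_{L^2_TH^{\sigma+1/2}} .
\]
\end{defi}

The range $\sigma,s>d/2$ is the one in which the constraints on $m$ and $\alpha$ are open. The set $\cO^{\sigma,s}$ is open in a closed cone of a Hilbert space, so it is a Baire space.

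\begin{defi}
For $x\in\T^d$, $\Re\lambda>0$ and $\omega\in\mathbb S^{d-1}$, the Penrose function of $U$ is
\[
\cP_U(x,\lambda,\omega)=c(x)\int_0^\infty e^{-\lambda y}\,i\omega\cdot(\cF_v\na_vf)(x,y\omega)\,dy=-c(x)\int_{\R^d}\frac{f(x,v)}{(\lambda+i\omega\cdot v)^2}\,dv .
\]
We call $U$ \emph{unstable} if $\cP_U$ takes the value $1$, and \emph{stable} if
\begin{equation}\label{OptP}\tag{Opt-P}
\kappa(U):=\inf_{x,\lambda,\omega}|1-\cP_U(x,\lambda,\omega)|>0 .
\end{equation}
The set of stable elements of $\cO^{\sigma,\sigma+1/2}$ is denoted by $\cS^\sigma$. For them we set
\[
\mathsf M_\sigma(U)=\nr U_{X^\sigma}+\nr{1/m}_{L^\infty}+\nr{1/\alpha}_{L^\infty}+1/\kappa(U).
\]
\end{defi}

This is the condition called the optimal Penrose condition in \cite{EHK}.

\begin{thm}\label{main}
Let $\sigma>(d+3)/2$ and $U^\ini\in\cS^\sigma$. There are $T^*\in(0,\infty]$ and a solution $U\in C([0,T^*);\cS^\sigma)$ of \eqref{TS} with datum $U^\ini$ such that, for all $T<T^*$,
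\[
\varrho,\ \rho_f\in L^2_TH^{\sigma+1/2},\qquad u\in L^2_TH^{\sigma+3/2}.
\]
It has the following properties.
\begin{enumerate}
\item Any solution of class $(\sigma',s')$ with the same datum, where $\sigma'>(d+3)/2$ and $s'>d/2$, equals $U$ as long as both are defined.
\item For $T<T^*$, the solution map is defined and continuous from a neighborhood of $U^\ini$ in $\cO^{\sigma,\sigma+1/2}$ to $\cX^\sigma_T$.
\item The time $T^*$ is bounded below in terms of $\mathsf M_\sigma(U^\ini)$. If $T^*<\infty$, then $\mathsf M_\sigma(U(t))\to\infty$ as $t\to T^*$.
\item If $U^\ini\in X^q$ with $q>\sigma$, then $U\in C([0,T^*);X^q)$.
\end{enumerate}
\end{thm}

The second result shows that the stability condition, the threshold $(d+3)/2$ and the shift of half a derivative are all necessary.

\begin{thm}\label{sharp}
Assume that $p'>0$, and let $\sigma,s>d/2$. Let $\cD\subset\cO^{\sigma,s}$ be the set of data having a solution of class $(\sigma,s)$ on some interval $[0,T]$, $T>0$.
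\begin{enumerate}
\item If $\sigma>(d+3)/2$ and $s=\sigma+1/2$, then $\cS^\sigma$ is the interior of $\cD$, and $\cD\setminus\cS^\sigma$ is meagre.
\item In all other cases, including $\sigma=(d+3)/2$, the set $\cD$ is meagre in $\cO^{\sigma,s}$.
\end{enumerate}
\end{thm}

\begin{rem}[Comparison with \cite{EHK}]
The main theorem of \cite{EHK} takes $(f^\ini,\varrho^\ini,u^\ini)\in\cH^\ell_r\times H^{\ell+1}\times H^\ell$, with $\ell$ and $r$ large. It assumes that $\varrho p'(\varrho)$ is nondecreasing and that
\begin{equation}\label{P}\tag{P}
\inf_{0<\theta\leq1}\ \inf_{x,\lambda,\omega}|1-\theta\,\cP_{U^\ini}(x,\lambda,\omega)|>0 .
\end{equation}
It gives a unique solution with $f\in C_T\cH^{\ell-1}_r$, $\varrho\in L^2_TH^\ell$ and $u\in C_TH^\ell\cap L^2_TH^{\ell+1}$. Such data belong to $\cS^{\ell-1/2}$, so Theorem \ref{main} gives existence for $\ell>(d+4)/2$, and uniqueness in that class for $\ell>(d+5)/2$. Condition \eqref{P} persists for a short time because $\cP_{U(t)}$ is continuous in $t$ for the uniform norm. Thus Theorem \ref{main} contains that result.
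\end{rem}

\begin{rem}[Condition \eqref{OptP} is strictly weaker than \eqref{P}]
Let $d=1$, $p'>0$, $m=1$, and let $f=F(v)$ be an even Schwartz function of mass less than $1$, with $vF'(v)<0$ except at $v=0,\pm1$, where $F'$ vanishes. In the variable $z=i\lambda$ we have $\cP=c\int F'(v)(v-z)^{-1}dv$. If $\Im z>0$, then $\Im(z\cP)=c\,\Im z\int vF'|v-z|^{-2}dv<0$, so $\cP\neq1$. For real $z$ we have $\Im\cP=\pi cF'(z)$, and $\cP(0)<0$. Take for $F$ a small perturbation of a bump supported in $[-\frac12,\frac12]$; then $\cP(1)=\cP(-1)>0$. A mass-preserving dilation in $v$ makes this value equal to $2$. The resulting datum satisfies \eqref{OptP} and violates \eqref{P}.
\end{rem}

\begin{rem}
Theorem \ref{sharp} concerns solutions that are as regular as their data. It makes no claim about solutions that lose derivatives. We also do not consider different exponents for $m$ and $u$.
\end{rem}

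\subsection{Overview of related works}
Baranger and Desvillettes \cite{BD} conjectured that thick spray equations are well-posed in Sobolev spaces. Linear stability around monotone radial profiles is proved in \cite{BDD}. For an inviscid gas, the resonance between sound waves and droplets, and the linear ill-posedness it may cause, are studied in \cite{BDFG}. To our knowledge, \cite{EHK} is the only published nonlinear well-posedness result for \eqref{TS}. Its authors leave open the replacement of \eqref{P} by \eqref{OptP}, and suggest for this purpose techniques of Carrapatoso, Han-Kwan and Rousset. They also announce an ill-posedness result for unstable data, obtained with Baradat. We have not seen these two works and do not use them.

The proof in \cite{EHK} builds on the study of the Vlasov--Benney equation by Han-Kwan and Rousset \cite{HKR}. We take from these two papers the idea that a Penrose condition is an ellipticity condition controlling $\rho_f$ in $L^2$ in time. For ill-posedness of singular Vlasov equations near unstable equilibria, see \cite{HKN,Ba}. Averaging lemmas \cite{GLPS} were used to lower the regularity in the Cauchy theory of Vlasov--Poisson by Jeong and Tae \cite{JT}.

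\subsection{Strategy of the proof}
Section \ref{sec:prelim} collects some tools and regularizes the system by adding $\eps\Delta_xf$ to the Vlasov equation. This moves $\lambda$ to the right, and therefore preserves \eqref{OptP}. In contrast, the regularization of the force used in \cite{EHK} multiplies $\cP_U$ by a number in $(0,1]$, which is the origin of \eqref{P}.

In Section \ref{sec:aver} we prove two averaging estimates for a force that is barely more than Lipschitz. The first gains half a derivative on $\rho_f$ and half a derivative on the source. The second shows that, for short times, $\rho_f$ can be computed as if there were no force. Both rely on Fourier multipliers that are monotone along free transport, a method used for averaging lemmas by Jabin, Lin and Tadmor \cite{JLT} and by Ars\'enio and Lerner \cite{AL}. They replace the straightening of characteristics in \cite{HKR,EHK}.

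Section \ref{sec:lin} treats the linearized kinetic equation by freezing its coefficients. Theorem \ref{main} is proved in Section \ref{sec:end}. The continuity of the flow comes from the Bona--Smith argument \cite{BS}, in the frequency envelope form described in \cite{IT}.

Section \ref{sec:sharp} contains the proof of Theorem \ref{sharp}. Near an unstable datum, the existence of a solution forces a smallness property of the datum at high frequencies, as for non-hyperbolic systems \cite{Me,LMX}. Unstable data are dense if $\sigma\leq(d+3)/2$. Finally, the relation $s=\sigma+1/2$ is imposed by the resonance between oscillations of $m$ and droplets travelling with them.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations and functional inequalities}
We fix $\delta\in(0,1/4)$, as small as needed, and set
\[
s_0=\frac d2+2\delta,\qquad\sigma_0=\frac{d+3}2+4\delta .
\]
Constants may depend on $d,r,p,\delta$ and on the Sobolev exponents. Time intervals have length $T\leq1$. The letter $\mu$ stands for $r$ or $r-1$, so that $\mu>d/2$. We write $L^2_\mu=\cH^0_\mu$ and, for functions of $v$,
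\[
\nr h_{V_\mu}=\nr{\jb v^\mu h}_{H^{1/2+2\delta}(\R^d)} .
\]
The variables dual to $(x,v)$ are $(k,\xi)$. We denote by $J$ and $\Lambda$ the multipliers $\jb k$ and $\jb{k,\xi}=(1+|k|^2+|\xi|^2)^{1/2}$. Note that $\rho_{\Lambda^qf}=J^q\rho_f$. The sign of $f$ plays no role in the estimates, and we allow signed data until the end of Section \ref{sec:end}.

We use freely the standard equivalence $\nr f_{\cH^q_\mu}\simeq\nr{\Lambda^qf}_{L^2_\mu}$, the tame estimates for products and compositions \cite{BCD}, and the inequalities
\begin{align}
\nr{aw}_{H^q}&\lesssim\nr a_{H^\nu}\nr w_{H^q},&&\nu>d/2,\ |q|\leq\nu,\label{prod}\\
\nr{[J^q,a]w}_{L^2}&\lesssim\nr{\na a}_{L^\infty}\nr w_{H^{q-1}}+\nr a_{H^q}\nr w_{L^\infty},&&q\geq1.\label{KP}
\end{align}
The second is due to Kato and Ponce \cite{KP}. In \eqref{prod} and in the next lemma, $a$ may take values in a Hilbert space.

\begin{lem}\label{comm}
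We have $\nr{[J^{-1/2},a]w}_{L^2}\lesssim\nr a_{H^{s_0}}\nr w_{H^{-1/2-\delta}}$.
\end{lem}
\begin{proof}
Use
$|\jb k^{-1/2}-\jb{k'}^{-1/2}|\lesssim\jb{k-k'}^\delta\jb{k'}^{-\delta}\big(\jb k^{-1/2}+\jb{k'}^{-1/2}\big)$,
and then \eqref{prod} with $\nu=d/2+\delta$ and $q=-1/2,0$.
\end{proof}

\begin{lem}\label{sum}
Let $Y^q$ be the domain of $A^q$, where $A\geq1$ is self-adjoint on a Hilbert space, and let $\sigma>0$. If $\nr{w_j}_{Y^0}\leq2^{-j\sigma}e_j$ and $\nr{w_j}_{Y^{\sigma+1}}\leq2^je_j$, then $\nr{\sum_jw_j}^2_{Y^\sigma}\lesssim\sum_je_j^2$.
\end{lem}
\begin{proof}
The spectral projection of $w_j$ on $\{2^i\leq A<2^{i+1}\}$ has $Y^\sigma$ norm $\lesssim\min(2^{(i-j)\sigma},2^{j-i})e_j$. Conclude by Young's inequality for sequences.
\end{proof}

\subsection{Bounds on the Penrose function}
\begin{lem}\label{trace}
For functions $h$ of $v$,
\begin{equation}\label{tr0}
|\cF_vh(\xi)|^2\lesssim\int\jb{\xi-\xi'}^{-4}\,|\cF_v(\jb v^\mu h)(\xi')|^2\,d\xi' .
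\end{equation}
Consequently, uniformly in $\omega\in\mathbb S^{d-1}$,
\begin{equation}\label{tr}
\int_0^\infty|\cF_vh(y\omega)|^2dy\lesssim\nr{\jb v^\mu h}_{L^2}^2,\qquad\int_0^\infty\jb y^{1+4\delta}|\cF_vh(y\omega)|^2dy\lesssim\nr h_{V_\mu}^2 .
\end{equation}
\end{lem}
\begin{proof}
Up to a constant, $\cF_vh$ is the convolution of $\cF_v(\jb v^\mu h)$ with $\cF_v(\jb v^{-\mu})$. Since $\jb v^{-\mu}\in H^2$, the Cauchy--Schwarz inequality gives \eqref{tr0}. For \eqref{tr}, use $\int\jb y^\theta\jb{y\omega-\xi'}^{-4}dy\lesssim\jb{\xi'}^\theta$ for $0\leq\theta\leq2$.
\end{proof}

For a vector field $G\in V_\mu$ and $\Re\lambda\geq0$, set
\[
\cP[G](\lambda,\omega)=\int_0^\infty e^{-\lambda y}\,i\omega\cdot\cF_vG(y\omega)\,dy .
\]
By \eqref{tr}, $|\cP[G]|\lesssim\nr G_{V_\mu}$. By density of Schwartz functions, $\cP[G]$ is continuous and tends to $0$ as $|\lambda|\to\infty$. Now $\cP_U(x,\cdot)=\cP[c(x)\na_vf(x,\cdot)]$, and
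\begin{equation}\label{Gf}
\nr{\na_vf}_{C^{2\delta}_xV_\mu}\lesssim\nr{\na_vf}_{H^{s_0}_xV_\mu}\lesssim\nr f_{\cH^{\sigma_0}_\mu}.
\end{equation}
Hence, on bounded subsets of $\cH^{\sigma_0}_\mu\times H^{s_0}$ where $m$ and $\alpha$ are bounded below, both $c\na_vf\in H^{s_0}_xV_\mu$ and $\kappa(U)$ are Lipschitz functions of $(f,m)$. In particular $\cS^\sigma$ is open for $\sigma>(d+3)/2$.

\subsection{Regularization of the system}
For $\eps\in[0,1]$ and a force field $E(t,x)$, let
\[
\cT_Eg=\pa_tg+v\cdot\na_xg+\dv_v[(E-v)g]-\eps\Delta_xg .
\]
We denote by $(S_\eps)$ the system \eqref{S0} with its first equation replaced by $\cT_Ef=0$. Constants do not depend on $\eps$, except in Lemma \ref{local}.

\begin{lem}\label{compact}
Let $d/2<\sigma'<\sigma$, $d/2<s'<s$ and $r'<r$. For some $\theta>0$, the $K$-bounded solutions of class $(\sigma,s)$ of the systems $(S_\eps)$ form a bounded subset of $C^\theta([0,T];\cH^{\sigma'}_{r'}\times H^{s'}\times H^{s'})$. Any sequence of them with $\eps_j\to0$ has a subsequence converging in that space, uniformly in time, to a $K$-bounded solution of \eqref{S0}.
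\end{lem}
\begin{proof}
By \eqref{prod} with $\nu=\min(\sigma,s)$ and $q=\nu-1$, the derivative $\pa_tU$ is bounded in $L^2_T(\cH^{-2}_{r-1}\times H^{-1}\times H^{-1})$. Interpolation gives the first claim. The embedding $\cH^\sigma_r\subset\cH^{\sigma'}_{r'}$ is compact, so Ascoli's theorem gives a convergent subsequence. We may assume $r'>d/2+1$, and then \eqref{prod} allows us to pass to the limit in every product. The bounds are preserved by weak lower semicontinuity.
\end{proof}

In particular solutions are weakly continuous in $X^{\sigma,s}$, and their bounds hold at every time.

\section{Averaging estimates with a Lipschitz force}\label{sec:aver}

In this section and the next, $E$ is a given real vector field and
\[
\tau=\int_0^T\big(1+\nr{E(t)}_{H^{\sigma_0-1/2}}\big)\,dt .
\]
Since $\sigma_0-1/2>d/2+1$, we have $\sum_k\jb k|\hat E(k)|\lesssim\nr E_{H^{\sigma_0-1/2}}$. A function $g$ is \emph{admissible} if $g\in L^\infty_TL^2_r$ and $\na_xg\in L^2_TL^2_r$. We use the norms
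\begin{gather*}
\nr F_{\sF_\mu}=\nr F_{L^2_TH^{-1/2}_xV_\mu},\qquad\nr g_{\sY_\mu}=\nr{\jb v^\mu g}_{L^2_TH^{1/2}_xH_v^{-1/2-\delta}},\\
\cN(g)=\nr g_{L^\infty_TL^2_r}+\sqrt\eps\,\nr{\na_xg}_{L^2_TL^2_r}+\nr{\rho_g}_{L^2_TH^{1/2}} .
\end{gather*}
By \eqref{prod}, for $\Psi=\Psi(t,x)$,
\begin{equation}\label{source}
\nr{\Psi\cdot G}_{\sF_\mu}\lesssim\nr\Psi_{L^2_TH^{-1/2}}\nr G_{L^\infty_TH^{s_0}_xV_\mu}.
\end{equation}
Throughout this section $g$ is an admissible solution of
\begin{equation}\label{lin}
\cT_Eg=F+S,\qquad F\in\sF_\mu,\quad S\in L^1_TL^2_\mu,
\end{equation}
and we write $D_\mu=\nr{g(0)}_{L^2_\mu}+\nr S_{L^1_TL^2_\mu}$ and $B_\mu=\nr g_{L^\infty_TL^2_\mu}$.

\subsection{Monotone multipliers}
\begin{lem}\label{mult}
Let $M\in C^1(\R^{2d})$ and $W\geq0$ satisfy, for some $C_*$,
\begin{equation}\label{hypM}
0\leq M\leq C_*,\qquad|\xi|\,|\na_{k,\xi}M|\leq C_*,\qquad k\cdot\na_\xi M\geq W-C_* .
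\end{equation}
Then $h=\jb v^\mu g$ satisfies, with a constant depending on $C_*$,
\[
\sup_{t\leq T}\sum_k\int M|\hat h|^2+\int_0^T\sum_k\int(W+\eps|k|^2M)|\hat h|^2\lesssim D_\mu B_\mu+\tau B_\mu^2+\int_0^T\sum_k\int M\,\big|\widehat{\jb v^\mu F}\big|\,|\hat h| .
\]
\end{lem}
\begin{proof}
We have $\cT_Eh=\jb v^\mu(F+S)+\mu\jb v^{-2}v\cdot(E-v)h$, and the last term has $L^1_TL^2$ norm $\lesssim\tau B_\mu$. Moreover
\begin{equation}\label{four}
\widehat{\cT_Eh}=\pa_t\hat h+(\xi-k)\cdot\na_\xi\hat h+\eps|k|^2\hat h+i\xi\cdot\sum_{k'}\hat E(k-k')\hat h(k',\xi).
\end{equation}
Multiply by $2M\overline{\hat h}$, integrate and take the real part. The transport term gives
\[
\sum_k\int\big(k\cdot\na_\xi M-\xi\cdot\na_\xi M-dM\big)|\hat h|^2\geq\sum_k\int W|\hat h|^2-C\nr h_{L^2}^2 .
\]
Since $E$ is real, the force term gives
\[
\sum_{k,k'}\int\big(M(k,\xi)-M(k',\xi)\big)\,i\xi\cdot\hat E(k-k')\,\hat h(k',\xi)\overline{\hat h(k,\xi)}\,d\xi .
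\]
By \eqref{hypM} and Young's inequality, its modulus is $\lesssim\sum_k|k||\hat E(k)|\,\nr h^2_{L^2}$. Integrating in time gives the estimate.

To justify the computation, replace the weight by $\jb v^\mu\jb{v/j}^{-1}$, so that $\na_\xi\hat h\in L^2$. Replace also $M$ and $W$ by their products with $\zeta(\Lambda/j')$, where $\zeta\geq0$ is a cutoff equal to $1$ near $0$. All the bounds above are uniform in $j$ and $j'$. Let $j'\to\infty$ and then $j\to\infty$. The term involving $F$ converges because $F\in L^2_TH_x^{-1/2}L^2_\mu$ and $g\in L^2_TH^1_xL^2_\mu$.
\end{proof}

Our multipliers are built from convex functions $a(\xi)$ with $|\na a|\leq1$ and $|\xi||\na^2a|\leq1$. For such $a$, the function $M_a=k\cdot\na a(\xi)/\Lambda$ satisfies
\begin{equation}\label{Ma}
|M_a|\leq|\na a|,\qquad|\xi||\na_{k,\xi}M_a|\leq4,\qquad k\cdot\na_\xi M_a\geq\frac{\na^2a(k,k)}\Lambda-1 .
\end{equation}

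\begin{propo}\label{smooth}
There is $\tau_0\in(0,1)$ such that, if $\tau\leq\tau_0$,
\[
B_\mu+\nr g_{\sY_\mu}+\sqrt\eps\,\nr{\na_xg}_{L^2_TL^2_\mu}\lesssim D_\mu+\nr F_{\sF_\mu}.
\]
In particular, for $\mu=r$, we have $\cN(g)\lesssim D_r+\nr F_{\sF_r}$.
\end{propo}
\begin{proof}
Take $a=\varphi(\jb\xi)$ with $\varphi(y)=y-y^{1-2\delta}$. With $Q=\xi\otimes\xi/\jb\xi^2$, we have $\na^2a=\varphi''Q+\jb\xi^{-1}\varphi'(I-Q)$, whence
\[
2\delta(1-2\delta)\jb\xi^{-1-2\delta}\leq\na^2a\leq\jb\xi^{-1}.
\]
Distinguishing $|k|\leq\jb\xi$ and $|k|>\jb\xi$, we see that $\jb k\jb\xi^{-1-2\delta}\lesssim1+\na^2a(k,k)/\Lambda$. Lemma \ref{mult} therefore applies to $M=2+M_a\in[1,3]$, with $W$ a small multiple of $\jb k\jb\xi^{-1-2\delta}$. Its right-hand side is $\lesssim D_\mu B_\mu+\tau B_\mu^2+\nr F_{\sF_\mu}\nr g_{\sY_\mu}$, and the first claim follows by absorption. Finally, \eqref{tr0} at $\xi=0$ gives $\nr{\rho_g}_{L^2_TH^{1/2}}\lesssim\nr g_{\sY_\mu}$.
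\end{proof}

\subsection{Comparison with free transport}
Define $\mathsf KF(t,x)$ by $\widehat{\mathsf KF}(t,0)=0$ and, for $k\neq0$,
\[
\widehat{\mathsf KF}(t,k)=\int_0^te^{-\eps|k|^2(t-t')}\hat F\big(t',k,(t-t')k\big)\,dt' .
\]
Let $\omega=k/|k|$. The change of variable $y=|k|(t-t')$, Minkowski's inequality and \eqref{tr} give
\begin{equation}\label{Kk}
\nr{\widehat{\mathsf KF}(\cdot,k)}_{L^2_T}\leq\frac1{|k|}\int_0^\infty\nr{\hat F(\cdot,k,y\omega)}_{L^2_T}\,dy\lesssim\frac1{|k|}\nr{\cF_xF(\cdot,k,\cdot)}_{L^2_TV_\mu}.
\end{equation}
Hence
\begin{equation}\label{K}
\nr{\mathsf KF}_{L^2_TH^{1/2}}\lesssim\nr F_{\sF_\mu}.
\end{equation}

\begin{propo}\label{free}
If $\tau\leq\tau_0$, then for all $R\geq1$,
\[
\nr{\rho_g-\mathsf KF}_{L^2_TH^{1/2}}\lesssim R^{-\delta/2}\nr F_{\sF_{r-1}}+R\big(D_{r-1}+\tau^{1/2}B_r\big).
\]
\end{propo}
\begin{proof}
In this proof $\mu=r-1$ and $h=\jb v^\mu g$.

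\emph{Step 1: a truncated Duhamel formula.} Let $0\leq\zeta\leq1$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $k\neq0$, the function
\[
t'\mapsto e^{-\eps|k|^2(t-t')}\,\zeta\big(|k|(t-t')/R\big)\,\hat g\big(t',k,(t-t')k\big)
\]
equals $\hat\rho_g(t,k)$ at $t'=t$. We differentiate it using \eqref{lin}, which is legitimate since $\jb vg\in L^\infty_TL^1$. This shows that $\hat\rho_g(t,k)-\widehat{\mathsf KF}(t,k)$ equals
\[
e^{-\eps|k|^2t}\zeta(|k|t/R)\,\hat g(0,k,tk)+\int_0^te^{-\eps|k|^2(t-t')}\Big[\zeta\hat S-\zeta\,i\xi\cdot\widehat{(E-v)g}-(1-\zeta)\hat F-\frac{|k|}R\zeta'\hat g\Big]dt',
\]
where $\xi=(t-t')k$, and $\zeta,\zeta'$ are evaluated at $|\xi|/R$.

We estimate these five terms in $L^2_TH^{1/2}$. By the first bound in \eqref{tr} and Minkowski's inequality, the first two contribute $O(D_\mu)$. The third contributes $O(R\tau B_r)$ in the same way, because $|\xi|\leq2R$. For the fourth, the integral in \eqref{Kk} is restricted to $y\geq R$, which gives $O(R^{-2\delta}\nr F_{\sF_\mu})$. By the Minkowski and Cauchy--Schwarz inequalities in $y$, the last one is $O(I)$, where
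\[
I^2=\sum_{k\neq0}\frac{|k|}R\int_0^T\int_R^{2R}|\hat g(t,k,y\omega)|^2\,dy\,dt .
\]

\emph{Step 2: the incoming flux.} Let $\mathcal I_k=\{\xi:|\xi|\leq3R,\ \omega\cdot\xi\geq R/2\}$. If $\xi\notin\mathcal I_k$ and $y\in[R,2R]$, then $|y\omega-\xi|\gtrsim R+|\xi|$. So \eqref{tr0} yields
\[
I^2\lesssim\sum_{k\neq0}\frac{|k|}R\int_0^T\int_{\mathcal I_k}|\hat h|^2+R^{-2}\nr g_{\sY_\mu}^2 .
\]
Take $a=(R^2+|\xi|^2)^{1/2}$ and $M=\max(M_a,0)^2$. If $|k|\geq R$ and $\xi\in\mathcal I_k$, then $M_a\gtrsim1$, $\na^2a\gtrsim1/R$ and $\Lambda\lesssim|k|$. If $|k|\leq R$, then $|k|/R\leq1$. By \eqref{Ma}, condition \eqref{hypM} therefore holds uniformly in $R$, with $W$ a small multiple of $R^{-1}|k|\mathbf 1_{\mathcal I_k}$.

The gain comes from the bound $M\leq\min(1,|\xi|^2/R^2)\leq(\jb\xi/R)^\delta$. With it, Lemma \ref{mult} and Proposition \ref{smooth} give
\[
I^2\lesssim D_\mu B_\mu+\tau B_\mu^2+R^{-\delta}\nr F_{\sF_\mu}\nr g_{\sY_\mu}+R^{-2}\nr g^2_{\sY_\mu}\lesssim R^\delta D_\mu^2+\tau B_r^2+R^{-\delta}\nr F^2_{\sF_\mu}.\qedhere
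\]
\end{proof}

\section{Analysis of the kinetic density}\label{sec:lin}

\subsection{The estimate under the optimal Penrose condition}
\begin{propo}\label{penrose}
Given $A\geq1$ and $\kappa\in(0,1]$, there are $\eta,C>0$ with the following property. Assume that the vector field $G(t,x,v)$ satisfies
\[
\sup_t\nr{G(t)}_{H^{s_0}_xV_r}\leq A,\qquad\inf_{x,\lambda,\omega}\big|1-\cP[G(0,x,\cdot)]\big|\geq\kappa,\qquad\tau+\sup_t\nr{G(t)-G(0)}_{H^{s_0}_xV_{r-1}}\leq\eta .
\]
Then every admissible solution of $\cT_Eg=\na\rho_g\cdot G+F+S$ satisfies
\[
\cN(g)\leq C\big(\nr{g(0)}_{L^2_r}+\nr F_{\sF_r}+\nr S_{L^1_TL^2_r}\big).
\]
\end{propo}
\begin{proof}
\emph{Step 1: frozen coefficients.} Suppose first that $G=G(v)$. On a mode $k\neq0$, the map $\rho\mapsto\mathsf K(\na\rho\cdot G)$ is the convolution in time with $e^{-\eps|k|^2t}\,ik\cdot\cF_vG(tk)\mathbf 1_{t>0}$. This kernel is integrable, and its Laplace transform is
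\[
\lambda\mapsto\cP[G]\big(\lambda/|k|+\eps|k|,\,k/|k|\big).
\]
One minus this function has a holomorphic inverse on $\{\Re\lambda>0\}$, bounded by $1/\kappa$. By the Paley--Wiener theorem, the inverse defines a causal operator of norm at most $1/\kappa$ on $L^2(0,\infty)$. Hence
\[
\kappa\nr{\rho_g}_{L^2_TH^{1/2}}\leq\nr{\rho_g-\mathsf K(\na\rho_g\cdot G)}_{L^2_TH^{1/2}} .
\]
Apply Proposition \ref{free} with the source $\na\rho_g\cdot G+F$, and apply \eqref{K} to $F$. Choosing $R$ so that $AR^{-\delta/2}$ is small compared to $\kappa$, we obtain
\begin{equation}\label{frozen}
\nr{\rho_g}_{L^2_TH^{1/2}}\leq C_1\big(\nr{g(0)}_{L^2_{r-1}}+\nr F_{\sF_{r-1}}+\nr S_{L^1_TL^2_{r-1}}+\tau^{1/2}\nr g_{L^\infty_TL^2_r}\big),
\end{equation}
with $C_1=C_1(A,\kappa)$.

\emph{Step 2: localization.} Write $D=\nr{g(0)}_{L^2_r}+\nr F_{\sF_r}+\nr S_{L^1_TL^2_r}$. Let $\sum_j\chi_j^2=1$ be a finite smooth partition of unity on $\T^d$, with $\chi_j$ supported in a ball $B(x_j,\beta)$. Set $G_j=G(0,x_j,\cdot)$ and $a_j=\chi_j(G-G_j)$. Then
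\begin{gather*}
\cT_E(\chi_jg)=\na(\chi_j\rho_g)\cdot G_j+a_j\cdot\na\rho_g+\chi_jF+\chi_jS+S_j,\\
S_j=(v\cdot\na\chi_j-\eps\Delta\chi_j)g-2\eps\na\chi_j\cdot\na_xg-\rho_g\na\chi_j\cdot G_j .
\end{gather*}
Below, $C_\beta$ depends on $\beta,A,\kappa$. We have $\nr{S_j}_{L^1_TL^2_{r-1}}\leq C_\beta T^{1/2}\cN(g)$. The H\"older continuity in $x$ gives $\nr{a_j(t,x)}_{V_{r-1}}\lesssim(\eta+A\beta^{2\delta})|\chi_j(x)|$. By interpolation, $\nr{\rho_g}_{L^2_TH^{1/2-\delta}}\lesssim T^\delta\cN(g)$. Lemma \ref{comm} therefore yields
\[
\Big(\sum_j\nr{a_j\cdot\na\rho_g}^2_{\sF_{r-1}}\Big)^{1/2}\leq C_0(\eta+A\beta^{2\delta})\nr{\rho_g}_{L^2_TH^{1/2}}+C_\beta T^\delta\cN(g),
\]
where $C_0$ does not depend on $\beta$. Since $[J^{1/2},\chi_j]$ is bounded on $L^2$, we also have
\[
\nr{\rho_g}_{L^2_TH^{1/2}}\leq\Big(\sum_j\nr{\chi_j\rho_g}^2_{L^2_TH^{1/2}}\Big)^{1/2}+C_\beta T^{1/2}\cN(g).
\]
Apply \eqref{frozen} to each $\chi_jg$ and take the $\ell^2$ sum. Fix $\beta$, and restrict $\eta$, so that $C_0C_1(\eta+A\beta^{2\delta})\leq1/2$. As $T\leq\tau$, we get
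\[
\nr{\rho_g}_{L^2_TH^{1/2}}\leq C_\beta\big(D+\tau^\delta\cN(g)\big).
\]
On the other hand, Proposition \ref{smooth} and \eqref{source} give $\cN(g)\lesssim D+A\nr{\rho_g}_{L^2_TH^{1/2}}$. The result follows after decreasing $\eta$.
\end{proof}

\subsection{Applying derivatives}
\begin{lem}\label{deriv}
Let $q\geq\sigma_0$ and $\cT_Ef=0$. Then $\cT_E\Lambda^qf=-J^qE\cdot\na_vf+\mathcal R$, with
\[
\nr{\mathcal R}_{L^2_r}\lesssim\big(1+\nr E_{H^{\sigma_0-1/2}}\big)\nr f_{\cH^q_r}+\nr E_{H^{q-1/2}}\nr f_{\cH^{\sigma_0}_r}.
\]
\end{lem}
\begin{proof}
In Fourier variables, $L^2_r$ is $\ell^2_kH^r_\xi$. A function that is bounded together with all its $\xi$-derivatives acts boundedly on $H^r_\xi$. By \eqref{four}, transport and friction contribute to $\mathcal R$ the multiplier $q\Lambda^{-2}\xi\cdot(\xi-k)$ applied to $\Lambda^qf$, which is of this type.

The force contributes $-\sum_{l+k'=k}\mathsf c(l,k',\xi)\,i\xi\cdot\hat E(l)\hat f(k',\xi)$, where
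\[
\mathsf c=\jb{l+k',\xi}^q-\Lambda'^q-\jb l^q,\qquad\Lambda'=\jb{k',\xi}.
\]
For every multi-index $\gamma$ we have $|\pa_\xi^\gamma\mathsf c|\lesssim\min(\jb l,\Lambda')\max(\jb l,\Lambda')^{q-1}$. For $\gamma=0$ this is the mean value theorem, and for $\gamma\neq0$ it holds term by term. Hence $\mathsf c\,\xi$ is the product of $\jb l\Lambda'^q+\jb l^{q-1/2}\Lambda'^{3/2}$ with a function whose $\xi$-derivatives of every order are bounded uniformly in $l,k'$. By Young's inequality, the contribution of the force is at most a constant times
\[
\sum_l\jb l|\hat E(l)|\;\nr f_{\cH^q_r}+\nr E_{H^{q-1/2}}\sum_{k'}\nr{\Lambda'^{3/2}\hat f(k',\cdot)}_{H^r_\xi}.
\]
The last sum is $\lesssim\nr f_{\cH^{\sigma_0}_r}$, because $\sigma_0-3/2>d/2$.
\end{proof}

Combining this lemma with Proposition \ref{smooth}, \eqref{source} and \eqref{Gf}, and absorbing, we get the following bound.

\begin{coro}\label{given}
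For $q\geq\sigma_0$ there is $\eta_q>0$ such that the following holds. If $\cT_Ef=0$, if $\Lambda^qf$ is admissible and if $T^{1/2}+\nr E_{L^2_TH^{q-1/2}}\leq\eta_q$, then $\cN(\Lambda^qf)\lesssim\nr{f(0)}_{\cH^q_r}$.
\end{coro}

\section{End of the proof of Theorem \ref{main}}\label{sec:end}

\subsection{Estimates for the fluid and for the nonlinear terms}
We write $\nr w_{\mathsf P^q}=\nr w_{L^\infty_TH^{q+1/2}}+\nr w_{L^2_TH^{q+3/2}}$.

\begin{lem}\label{fluid}
Let $q\geq\sigma_0$. If $\pa_tm+\dv(mu)=0$ and $\pa_tn+\dv(nu)=h$, then
\begin{align*}
\tfrac d{dt}\nr m_{H^{q+1/2}}&\lesssim\nr u_{W^{1,\infty}}\nr m_{H^{q+1/2}}+\nr m_{W^{1,\infty}}\nr u_{H^{q+3/2}},\\
\tfrac d{dt}\nr n_{H^{1/2}}&\lesssim\nr u_{H^{s_0+1}}\nr n_{H^{1/2}}+\nr h_{H^{1/2}} .
\end{align*}
If $\pa_tw-a\cL w=h$, then, with constants depending on $\inf a>0$ and $\sup a$,
\begin{align*}
\nr w_{\mathsf P^q}&\lesssim\nr{w(0)}_{H^{q+1/2}}+\nr h_{L^2_TH^{q-1/2}}+T^{1/2}\sup_t\big(\nr a_{W^{1,\infty}}\nr w_{H^{q+1/2}}+\nr a_{H^q}\nr w_{W^{2,\infty}}\big),\\
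\nr w_{\mathsf P^0}&\lesssim\nr{w(0)}_{H^{1/2}}+\nr h_{L^2_TH^{-1/2}}+T^{\delta/2}\nr a_{L^\infty_TH^{s_0}}\nr w_{\mathsf P^0}.
\end{align*}
\end{lem}
\begin{proof}
The first two bounds are $L^2$ estimates for $J^{q+1/2}m$ and $J^{1/2}n$. For the commutators with $u\cdot\na$, use \eqref{KP} in the first case and $|\jb k^{1/2}-\jb{k'}^{1/2}|\leq|k-k'|\jb{k'}^{-1/2}$ in the second.

Next, if $\pa_tz-a\cL z=\tilde h$, testing against $z-\cL z$ gives
\[
\nr z_{L^\infty_TH^1}+\nr z_{L^2_TH^2}\lesssim\nr{z(0)}_{H^1}+\nr{\tilde h}_{L^2_TL^2}.
\]
Apply this to $z=J^{q-1/2}w$, using \eqref{KP}. Then apply it to $z=J^{-1/2}w$, using Lemma \ref{comm} and $\nr w_{L^2_TH^{3/2-\delta}}\leq T^{\delta/2}\nr w_{\mathsf P^0}$.
\end{proof}

The next lemma is at fixed time. Note that the $X^{\sigma_0}$ norm controls $\rho_f,j_f$ in $W^{1,\infty}$ and $m,u$ in $W^{2,\infty}$.

\begin{lem}\label{nonlin}
Consider states with $m,\alpha\geq1/L$. The following bounds hold with constants depending on $L$.
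\begin{enumerate}
\item If $\nr U_{X^{\sigma_0}}\leq L$ and $q\geq\sigma_0$, then
\[
\nr{J^qE+c\na J^q\rho_f}_{H^{-1/2}}\lesssim\nr U_{X^q},\qquad\nr{(E,\na P,\Gamma)}_{H^{q-1/2}}\lesssim\nr U_{X^q}+\nr{\rho_f}_{H^{q+1/2}} .
\]
\item Let $\nr{U_1}_{X^{\sigma_0}}\leq L$ and $\nr{U_2}_{X^{\sigma_0,s_0}}\leq L$. Set $(g,n,w)=U_1-U_2$ and $\phi=P_1-P_2$. Then
\begin{equation}\label{dphi}
\na\phi=c_2\na\rho_g+b_2\na n+\mathsf r,\qquad\Gamma_1-\Gamma_2=-u_2\cdot\na w-\varrho_2^{-1}\na\phi+\mathsf r',
\end{equation}
with $\nr{(\phi,\mathsf r,\mathsf r')}_{L^2}\lesssim\nr{U_1-U_2}_{X^0}$. In particular,
\[
\nr{(\na\phi,\Gamma_1-\Gamma_2)}_{H^{-1/2}}\lesssim\nr{U_1-U_2}_{X^0}+\nr{\rho_g}_{H^{1/2}} .
\]
\end{enumerate}
\end{lem}
\begin{proof}
(1) Since $\nr m_{L^2}\geq1/L$, smooth functions of $(m,\rho_f)$ have $H^q$ norm $\lesssim\nr U_{X^q}$. By \eqref{bc},
\[
J^qE+c\na J^q\rho_f=J^qu-[J^q,c]\na\rho_f-J^q(b\na m).
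\]
Now use \eqref{KP} and the tame product estimate.

(2) We have $\mathsf r=(c_1-c_2)\na\rho_{f_1}+(b_1-b_2)\na m_1$. Likewise, the only derivatives in $\mathsf r'$ fall on $U_1$. So $\phi,\mathsf r,\mathsf r'$ are pointwise $\lesssim|\rho_g|+|j_g|+|n|+|w|$. The last bound follows from \eqref{prod}.
\end{proof}

\subsection{Local solutions of the regularized system}
\begin{lem}\label{local}
Let $\eps>0$, $q\geq\sigma_0$, $\nr{U^\ini}_{X^q}\leq K$ and $m^\ini,\alpha^\ini\geq1/K$. For some $T=T(\eps,q,K)>0$, the system $(S_\eps)$ has a solution $U\in\cX^q_T$ with datum $U^\ini$, such that $\Lambda^qf$ is admissible and $m,\alpha\geq1/(2K)$.
\end{lem}
\begin{proof}
Consider the set of pairs $(\bar E,\bar u)$ with $\nr{\bar E}_{L^2_TH^{q-1/2}}\leq\eta_q/2$ and $\nr{\bar u}_{\mathsf P^q}\leq K'$. It is complete for the norm of $L^2_TH^{-1/2}\times\mathsf P^0$. Given such a pair, solve successively, with datum $U^\ini$,
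\[
\cT_{\bar E}f=0,\qquad\pa_tm+\dv(m\bar u)=0,\qquad\pa_tu-m^{-1}\cL u=\Gamma(f,m,\bar u),
\]
and set $E=u-\na p(m/(1-\rho_f))$. These linear problems are classical for smooth coefficients and data. The general case follows by approximation, using the bounds below.

Corollary \ref{given} gives $\cN(\Lambda^qf)\lesssim K$. Interpolating between $L^2_TH^q$ and $L^2_TH^{q+1}$, we obtain
\begin{equation}\label{quarter}
\nr{\rho_f}_{L^2_TH^{q+1/2}}\lesssim(T/\eps)^{1/4}\cN(\Lambda^qf).
\end{equation}
For small $T$, Lemma \ref{fluid} gives $\nr m_{L^\infty_TH^{q+1/2}}\leq2K$. Since $\pa_tm$ and $\pa_t\rho_f$ are bounded in $L^\infty_TL^2$, interpolation gives $m,\alpha\geq1/(2K)$ for small $T$. Lemmas \ref{fluid} and \ref{nonlin} then show that $\nr u_{\mathsf P^q}\leq C(K)+O(T^{1/4})$ and $\nr E_{L^2_TH^{q-1/2}}=O(T^{1/4})$. So the map $(\bar E,\bar u)\mapsto(E,u)$ preserves our set if $K'=C(K)+1$ and $T$ is small.

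Take two pairs at distance $\mathsf d$. The difference $g=f_1-f_2$ solves $\cT_{\bar E_1}g=(\bar E_2-\bar E_1)\cdot\na_vf_2$, so $\cN(g)\lesssim\mathsf d$ by Proposition \ref{smooth}. As in \eqref{quarter}, $\nr{\rho_g}_{L^2_TH^{1/2}}\lesssim T^{1/4}\mathsf d$. Lemma \ref{fluid} gives $\nr{m_1-m_2}_{L^\infty_TH^{1/2}}\lesssim T^{1/2}\mathsf d$. By Lemma \ref{nonlin}(2) and the $\mathsf P^0$ estimate, the images are at distance $\lesssim T^{1/4}\mathsf d$. The map is thus a contraction for small $T$, and its fixed point provides the solution.
\end{proof}

\subsection{The bootstrap and the existence of a solution}
\begin{propo}\label{exist}
Let $q\geq\sigma>\sigma_0$ and $K\geq1$. There are $T,C>0$, depending on $K,\sigma,q$, such that every $U^\ini\in X^q$ with $m^\ini,\alpha^\ini>0$ and $\mathsf M_\sigma(U^\ini)\leq K$ has a solution of \eqref{S0} on $[0,T]$ satisfying
\[
\nr U_{\cX^\sigma_T}+\sup_t\mathsf M_\sigma(U(t))\leq C,\qquad\nr U_{\cX^q_T}\leq C\nr{U^\ini}_{X^q}.
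\]
\end{propo}
\begin{proof}
Let $\eps>0$, and let $U\in\cX^q_T$ solve $(S_\eps)$ with $\Lambda^qf$ admissible. Set
\[
\mathcal B(T)=T^{1/2}+\nr E_{L^2_TH^{\sigma_0-1/2}}+\sup_{t\leq T}\nr{U(t)-U^\ini}_{\cH^{\sigma_0}_{r-1}\times H^{\sigma_0+1/2}\times H^{\sigma_0+1/2}} .
\]
By Lemma \ref{compact}, this is a continuous function of $T$, and it vanishes at $T=0$.

Assume that $\mathcal B(T)\leq\eta$, with $\eta=\eta(K,\sigma,q)$ small. Then $m,\alpha,\kappa(U(t))\geq1/(2K)$. Corollary \ref{given} at level $\sigma_0$ gives $\nr U_{L^\infty_TX^{\sigma_0}}\leq C(K)$. Moreover $\tau\leq\eta T^{1/2}$, and $G=c\na_vf$ satisfies the assumptions of Proposition \ref{penrose}, with $A$ and $\kappa$ depending only on $K$. By Lemma \ref{deriv}, the function $g=\Lambda^qf$ solves
\[
\cT_Eg=\na\rho_g\cdot G-\big(J^qE+c\na J^q\rho_f\big)\cdot\na_vf+\mathcal R .
\]
Proposition \ref{penrose}, together with \eqref{source} and Lemmas \ref{deriv}, \ref{fluid} and \ref{nonlin}, gives
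\begin{align*}
\nr f_{L^\infty_T\cH^q_r}+\nr{\rho_f}_{L^2_TH^{q+1/2}}+\nr m_{L^\infty_TH^{q+1/2}}&\leq C\big(\nr{U^\ini}_{X^q}+T^{1/2}\nr U_{\cX^q_T}\big),\\
\nr u_{\mathsf P^q}&\leq C\big(\nr{U^\ini}_{X^q}+\nr{\rho_f}_{L^2_TH^{q+1/2}}+T^{1/2}\nr U_{\cX^q_T}\big),
\end{align*}
where $C=C(K,q)$. For $\eta$ small it follows that $\nr U_{\cX^q_T}\leq C\nr{U^\ini}_{X^q}$. The same argument at level $\sigma$ gives $\nr U_{\cX^\sigma_T}\leq C$.

This last bound implies $\nr E_{L^2_TH^{\sigma-1/2}}\leq C$ and $\nr E_{L^2_TL^2}\leq CT^{1/2}$. By interpolation and Lemma \ref{compact}, $\mathcal B(T)\leq CT^\theta$ for some $\theta>0$. Choose $T_0$ with $CT_0^\theta\leq\eta/2$. By continuity, $\mathcal B\leq\eta$ as long as the solution exists in $[0,T_0]$. The $X^q$ norm and the lower bounds on $m,\alpha$ thus remain under control, and finitely many applications of Lemma \ref{local} reach the time $T_0$. Neither $T_0$ nor the bounds depend on $\eps$. We conclude by Lemma \ref{compact}.
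\end{proof}

From now on $\eps=0$. For these solutions $E\in L^1_TW^{1,\infty}$, so $f$ is the push-forward of $f^\ini$ by the characteristic flow. It follows that $f\in C([0,T];L^2_r)$, and that $f\geq0$ if $f^\ini\geq0$.

\subsection{Uniqueness of the solution}
\begin{propo}\label{stab}
Let $\sigma>\sigma_0$ and $s>s_0$. Let $U_1$ be a solution with $\nr{U_1}_{\cX^{\sigma_0}_T}\leq K$ and $m_1,\alpha_1\geq1/K$. Let $U_2$ be a $K$-bounded solution of class $(\sigma,s)$ with $\kappa(U_2(0))\geq1/K$. If $T$ is small in terms of $K$, then
\[
\nr{U_1-U_2}_{\cX^0_T}\leq C(K)\nr{U_1(0)-U_2(0)}_{X^0}.
\]
\end{propo}
\begin{proof}
With the notation of Lemma \ref{nonlin}(2), $g$ is admissible and
\begin{equation}\label{diff}
\left\{\begin{aligned}
\cT_{E_1}g&=(\na\phi-w)\cdot\na_vf_2,\\
\pa_tn+\dv(nu_2)&=-\dv(m_1w),\\
\pa_tw-m_2^{-1}\cL w&=\Gamma_1-\Gamma_2+(m_1^{-1}-m_2^{-1})\cL u_1 .
\end{aligned}\right.
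\end{equation}
For the field $E_1$ we have $\tau\lesssim T^{1/2}$. By Lemma \ref{compact}, $G=c_2\na_vf_2$ satisfies the assumptions of Proposition \ref{penrose} for small $T$. By \eqref{dphi}, the source of the first equation is $\na\rho_g\cdot G+F$, with $\nr F_{\sF_r}\lesssim T^{1/2}\nr{U_1-U_2}_{\cX^0_T}$. Let
\[
D=\nr{U_1(0)-U_2(0)}_{X^0}+T^{\delta/2}\nr{U_1-U_2}_{\cX^0_T}.
\]
Proposition \ref{penrose} gives $\cN(g)\lesssim D$. Lemmas \ref{fluid} and \ref{nonlin} give $\nr n_{L^\infty_TH^{1/2}}\lesssim D$ and $\nr w_{\mathsf P^0}\lesssim D+\cN(g)$. The result follows by absorption.
\end{proof}

\subsection{Continuity of the flow and conclusion}
Let $U^\ini\in\cS^\sigma$, and take $\delta$ such that $\sigma_0<\sigma$. The spaces $X^q$ form a scale as in Lemma \ref{sum}, with $A=(\jb v^{-r}\Lambda\jb v^r,J,J)$. Let $\Pi_j$ be the spectral projection on $\{A\leq2^j\}$.

The lower bounds on $m$, $\alpha$ and $\kappa$ are stable under small perturbations in $X^{\sigma_0}$. So there are a ball $B\subset X^\sigma$ around $U^\ini$ and $K,j_0$ such that Proposition \ref{exist} applies to $V$ and to $\Pi_jV$, for all $V\in B$ and $j\geq j_0$. We use it with $q=\sigma$ for $V$ and with $q=\sigma+1$ for $\Pi_jV$. Denote the solutions by $\Phi(V)$ and $\Phi(\Pi_jV)$, on a common interval $[0,T]$ where Proposition \ref{stab} applies.

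The seminorms
\[
e_j(V)=2^{j\sigma}\nr{(1-\Pi_j)V}_{X^0}+2^{-j}\nr{\Pi_{j+1}V}_{X^{\sigma+1}}
\]
satisfy $\sum_je_j(V)^2\lesssim\nr V^2_{X^\sigma}$. By Propositions \ref{exist} and \ref{stab}, the difference $\Phi(\Pi_{j+1}V)-\Phi(\Pi_jV)$ is $O(2^{-j\sigma}e_j)$ in $\cX^0_T$ and $O(2^je_j)$ in $\cX^{\sigma+1}_T$. Also $\Phi(\Pi_jV)\to\Phi(V)$ in $\cX^0_T$. Apply Lemma \ref{sum} at each time, and also in the scale $L^2_TH^q$. This gives
\[
\nr{\Phi(V)-\Phi(\Pi_jV)}^2_{\cX^\sigma_T}\lesssim\sum_{i\geq j}e_i(V)^2 .
\]
The right-hand side tends to $0$ uniformly on compact subsets of $B$. By interpolation between the levels $0$ and $\sigma+1$, each $\Phi(\Pi_jV)$ belongs to $C([0,T];X^\sigma)$, and each map $\Phi\circ\Pi_j:B\to\cX^\sigma_T$ is continuous. Both properties therefore pass to $\Phi$.

We now extend the solution to a maximal interval $[0,T^*)$. Property (1) follows from Proposition \ref{stab}, with $\delta$ small, applied from the last time at which the two solutions agree. Property (2) follows by covering $[0,T]$ with finitely many intervals as above. Property (3) holds because the time in Proposition \ref{exist} is controlled by $\mathsf M_\sigma$.

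For (4), suppose that the maximal time $T_q^*$ in $\cS^q$ is smaller than $T^*$. Then $\mathsf M_\sigma(U(t))$ is bounded on $[0,T^*_q]$. Proposition \ref{exist}, applied shortly before $T^*_q$, bounds $\mathsf M_q(U(t))$ up to $T^*_q$. This contradicts (3), and Theorem \ref{main} is proved. \qed

\section{Optimality: proof of Theorem \ref{sharp}}\label{sec:sharp}

We now assume $p'>0$, so that $b,c>0$, and we fix $\sigma,s>d/2$. Topological notions are relative to $\cO^{\sigma,s}$. For an integer $K\geq1$, let $\cD_K$ be the set of data having a $K$-bounded solution of class $(\sigma,s)$ on $[0,1/K]$. Then $\cD=\bigcup_K\cD_K$, and each $\cD_K$ is closed by Lemma \ref{compact}.

The set $\cU$ of unstable data is open. This follows from Hurwitz's theorem, since $\cP_U$ is holomorphic in $\lambda$, tends to $0$ as $\Re\lambda\to\infty$, and depends continuously on $U$, locally uniformly in $\lambda$.

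We call a datum \emph{regular} if $m,u$ are smooth and $f$ is a positive Schwartz function. Regular data are dense: truncate in $v$, mollify, and add a small Gaussian.

\subsection{Unstable data}
\begin{propo}\label{unstable}
The interior of $\cD_K$ does not meet $\cU$, and hence does not meet $\overline{\cU}$.
\end{propo}
\begin{proof}
Suppose that $\cD_K$ contains the ball of radius $2\eta$ around $U_*$, and that $\cP_{U_*}(x_0,\lambda,\omega)=1$ with $\Re\lambda>0$. Let $\nu=\min(\sigma,s)$ and $\psi(v)=(\lambda+i\omega\cdot v)^{-1}$. For small $\gamma\in(0,1/K)$, take a smooth $\chi\geq0$ supported in $B(x_0,\gamma)$, with $\nr\chi_{L^2}=1$. For large $N$, choose $k_N\in\Z^d$ with $|k_N-N\omega|\leq\sqrt d$, and set
\[
\varphi_N=\chi e^{-ik_N\cdot x},\qquad\pi_N=\eta N^{-\nu}\chi\,\big(1+\cos(k_N\cdot x)\big).
\]
If $\sigma\leq s$, add $\pi_N(x)h(v)$ to $f_*$, where $0\leq h\in C_c^\infty$ and $\nr{\jb v^rh}_{L^2}=1$. If $\sigma>s$, add $\pi_N$ to $m_*$. The norm of the perturbation tends to $\eta/\sqrt2$ as $N\to\infty$. So for large $N$ the new datum has a $K$-bounded solution $U$.

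\emph{Step 1: an equation for the unstable mode.} Consider the moments
\[
A=\int f\psi\,dv,\qquad B=\int fv\psi\,dv,\qquad Q=\int f\psi^2dv,\qquad Z=\int f(u-v)\cdot\na\psi\,dv .
\]
They are bounded in $L^\infty_TH^\nu$. Write $\pa_\omega=\omega\cdot\na$, and let $B^\perp$ be the part of $B$ orthogonal to $\omega$. The Vlasov equation gives $\pa_tA+\dv B=iQ\,\pa_\omega P+Z$. Since $\lambda A+i\omega\cdot B=\rho_f$, this reads
\[
(\pa_t+i\lambda\pa_\omega)A=i(1+cQ)\pa_\omega\rho_f+ibQ\,\pa_\omega m-\dv B^\perp+Z .
\]
Let $\beta$ be the value at $x_0$ of $-bQ\psi(u)$ for the datum $U_*$. It is nonzero, because $cQ=-1$ there. Adding $\beta$ times the mass equation, we find
\begin{equation}\label{mode}
(\pa_t+i\lambda\pa_\omega)(A+\beta m)=D_1\pa_\omega\rho_f+D_2\pa_\omega m-\dv(B+\beta mu)^\perp+Z-\beta m\,\pa_\omega(\omega\cdot u),
\end{equation}
where
\[
D_1=i(1+cQ),\qquad D_2=i\big(bQ+\beta(\lambda+i\omega\cdot u)\big).
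\]
For the datum $U_*$, both coefficients vanish at $x_0$. By Lemma \ref{compact} they are H\"older continuous in $(t,x)$, uniformly in $N$ and $\gamma$. Hence
\begin{equation}\label{smallD}
|D_1|+|D_2|\leq C\gamma^\theta+o(1)\quad\text{on }[0,\gamma]\times B(x_0,\gamma).
\end{equation}
Here and below, $C$ and $\theta>0$ do not depend on $\gamma$, and $o(1)$ refers to $N\to\infty$ with $\gamma$ fixed.

\emph{Step 2: testing against the wave packet.} Splitting a function $w$ at frequency $N/2$, and using $\nu>1/2$, we see that
\[
\nr{we^{-ik_N\cdot x}}_{H^{1-\nu}}\lesssim N^{1-\nu}\big(\nr w_{L^2}+N^{-1/2}\nr w_{H^\nu}\big).
\]
Multiply \eqref{mode} by $\varphi_N$ and integrate. By this bound and \eqref{smallD}, the first two terms on the right contribute at most $N^{1-\nu}(C\gamma^\theta+o(1))$ for $t\leq\gamma$. The function $e^{ik_N\cdot x}(\na+iN\omega)\varphi_N$ is smooth uniformly in $N$, and $u$ is bounded in $L^2_TH^{\nu+1}$. Thus $a(t)=\int(A+\beta m)\varphi_N\,dx$ satisfies
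\[
|a'-\lambda Na|\leq N^{1-\nu}\big(C\gamma^\theta+o(1)\big)+N^{-\nu}e_N(t),\qquad0\leq t\leq\gamma,
\]
with $e_N$ bounded in $L^2(0,\gamma)$ as $N\to\infty$. We integrate $(e^{-\lambda Nt}a)'$ over $[0,\gamma]$. Since $\Re\lambda>0$ and $a(\gamma)$ is bounded, we obtain
\[
N^\nu|a(0)|\leq C\gamma^\theta+o(1).
\]
On the other hand, the contribution of $U_*$ to $a(0)$ is a Fourier coefficient of a fixed $H^\nu$ function, so it is $o(N^{-\nu})$. Therefore $N^\nu a(0)$ tends to $\frac\eta2\int h\psi\,dv$ if $\sigma\leq s$, and to $\frac\eta2\beta$ if $\sigma>s$. These limits do not depend on $\gamma$, and they are nonzero since $\Re\psi>0$ and $\beta\neq0$. For small $\gamma$ this is a contradiction.
\end{proof}

\subsection{Density of unstable data}
\begin{lem}\label{dense}
If $\sigma>(d+3)/2$, every datum with $\kappa(U)=0$ lies in $\overline\cU$. If $\sigma\leq(d+3)/2$, then $\cU$ is dense.
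\end{lem}
\begin{proof}
For real $h\in C_c^\infty(\R)$, let
\[
L_\gamma(h)=\int\frac{h(y)}{(y-i\gamma)^2}\,dy,\qquad L_0(h)=\lim_{\gamma\downarrow0}L_\gamma(h)=\mathrm{p.v.}\int\frac{h'(y)}y\,dy+i\pi h'(0).
\]
Choose four smooth, compactly supported probability densities $h_1,\dots,h_4$. The first is even and nonincreasing in $|y|$, the second vanishes near $0$, and $h_3'(0)>0>h_4'(0)$. Then $L_0(h_1)<0<L_0(h_2)$, and $\Im L_0(h_3)>0>\Im L_0(h_4)$. So $0$ is interior to the convex hull of the four numbers $L_0(h_j)$. Below, $\vartheta$ is a smooth compactly supported probability density in $d-1$ variables, omitted if $d=1$.

\emph{The case $\sigma>(d+3)/2$.} The function $\cP_U$ is continuous up to $\Re\lambda=0$ and vanishes at infinity. If $\kappa(U)=0$ and $U\notin\cU$, then $\cP_U(x_0,-iy_0,\omega)=1$ for some $x_0$, $\omega$ and $y_0\in\R$. Since $f\geq0$, this forces $\rho_f(x_0)>0$. Set
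\[
z_j(\gamma)=1-c(x_0)\rho_f(x_0)L_\gamma(h_j).
\]
Replacing $h_j$ by $a^{-1}h_j(\cdot/a)$ multiplies $L_0(h_j)$ by $a^{-2}$. Taking $a$ small, we may thus assume that the convex hull of the $z_j(\gamma)$ contains a fixed disc around $0$ for all small $\gamma\geq0$. Hence there are $t_j\geq0$, tending to $0$ with $\gamma$, such that
\[
1-\cP_U(x_0,\gamma-iy_0,\omega)+\sum_jt_jz_j(\gamma)=0 .
\]
Replace $f$ by
\[
\Big(1+\sum_jt_j\Big)^{-1}\Big(f+\rho_f(x)\sum_jt_j\,h_j(\omega\cdot v-y_0)\,\vartheta(v^\perp)\Big).
\]
This does not change $\rho_f$ or $c$. The new Penrose function equals $1$ at $(x_0,\gamma-iy_0,\omega)$, and the new datum tends to $U$ as $\gamma\downarrow0$.

\emph{The case $\sigma\leq(d+3)/2$.} Let $U$ be regular. By the first case, it suffices to approximate $U$ by regular data with $\kappa=0$. The real linear map $h\mapsto(\int h,L_0(h))\in\R\times\mathbb C$ is onto, as the $h_j$ show. Choose $h$ with
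\[
\int h=0,\qquad c(0)L_0(h)=1-\cP_U(0,0,e_1).
\]
Let $\chi$ be a smooth cutoff near $x=0$ with $\chi(0)=1$, and set
\[
w_j=2^{-j}\chi(2^jx)\,h(2^jv_1)\,\vartheta(v_2,\dots,v_d),\qquad f_N=f+\frac1N\sum_{j=N+1}^{2N}w_j .
\]
Then $\rho_{f_N}=\rho_f$, and $f_N>0$ for large $N$. Since $L_0(2^{-j}h(2^j\cdot))=L_0(h)$, the Penrose function of $(f_N,m,u)$ equals $1$ at $(0,0,e_1)$. Finally $\nr{w_j}_{\cH^q_r}\lesssim2^{j(q-(d+3)/2)}$ for all $q\geq0$. By Lemma \ref{sum}, $\nr{f_N-f}_{\cH_r^{(d+3)/2}}\lesssim N^{-1/2}$.
\end{proof}

\subsection{Necessity of the shift of half a derivative}
\begin{propo}\label{shift}
If $\sigma>(d+3)/2$ and $s\neq\sigma+1/2$, then $\cD_K$ has empty interior.
\end{propo}
\begin{proof}
Otherwise the interior contains a regular datum $U_*^\ini$. After a small perturbation we may assume that
\begin{equation}\label{nondeg}
\int_{\{v_1=u^\ini_{*,1}(0)\}}\pa_{v_1}f^\ini_*(0,v)\,dv_2\cdots dv_d\neq0 .
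\end{equation}
By Proposition \ref{unstable} and Lemma \ref{dense}, $U_*^\ini$ is stable. By Theorem \ref{main}(4), the method of characteristics and the equations, its solution $U_*$ is smooth, and $f_*$ is Schwartz in $v$. We work on a short interval $[0,T]$, with $T\leq1/K$ independent of the large integer $N$ below.

Let $\sU(t,t')$ be the propagator of $\cT_{E_*}$. It is the push-forward by the characteristic flow, and it is bounded on every $\cH^q_r$. Let $\Theta$ solve
\[
\pa_t\Theta+u_*\cdot\na\Theta=0,\qquad\Theta(0,x)=x_1 .
\]
Then $\Theta-x_1$ is periodic and $\na\Theta=e_1+O(T)$.

\emph{Step 1: amplitudes.} For a sequence $\psi_N(t,x)$, we denote by $[\psi]_q$ the limit of $N^qe^{-iN\Theta}\psi_N$ in distributions on $(0,T)\times\T^d$, when it exists. For a test function $a$ and any real $q$, we have $\nr{ae^{-iN\Theta}}_{L^2_TH^{-q}}=O(N^{-q})$; for $q>0$, integrate by parts in $x_1$. It follows that:
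\begin{itemize}
\item if $\psi_N$ is bounded in $L^2_TH^q$, then $[\psi]_q$ exists along a subsequence;
\item if $\nr{\psi_N}_{L^2_TH^{q'}}=o(N^{q'-q})$ for some $q'$, then $[\psi]_q=0$.
\end{itemize}
We extract subsequences without further mention. If $[\psi]_q$ exists, then $[\psi]_{q'}=0$ for $q'<q$, and
\[
[\na_{t,x}\psi]_{q-1}=i\na_{t,x}\Theta\,[\psi]_q,\qquad[(\pa_t+u_*\cdot\na)\psi]_q=(\pa_t+u_*\cdot\na)[\psi]_q .
\]

\emph{Step 2: the response of the droplets.} Let $h(t,x,v)$ be smooth and Schwartz in $v$, and set
\[
Z_\pm[h]=\int_0^\infty\Big(\int e^{\mp iy(v-u_*)\cdot\na\Theta}h\,dv\Big)dy .
\]
By Fourier inversion,
\[
Z[h]:=Z_+[h]+Z_-[h]=\frac{2\pi}{|\na\Theta|}\int_{\{(v-u_*)\cdot\na\Theta=0\}}h .
\]
We claim that, if the continuous functions $\psi_N$ are bounded in $L^2_TH^{-1/2}$, then
\begin{equation}\label{resp}
\Big[\int\!\!\int_0^t\sU(t,t')(\psi h)\,dt'dv\Big]_{1/2}=Z_+[h]\,[\psi]_{-1/2},\qquad\Big[\int\!\!\int_t^T\sU(t,t')(\psi h)\,dt'dv\Big]_{1/2}=Z_-[h]\,[\psi]_{-1/2}.
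\end{equation}
Pair the first integral with $N^{1/2}ae^{-iN\Theta}$, where $a$ is a test function. The result is $\iint N^{-1/2}e^{-iN\Theta}\psi_Na_N\,dx\,dt'$, with
\[
a_N(t',x)=\int_0^{N(T-t')}\Big(\int e^{-iy\varphi}a(t,\mathrm X)\,h(t',x,v)\,dv\Big)dy,\qquad\varphi=\frac{\Theta(t,\mathrm X)-\Theta(t',x)}{t-t'} .
\]
Here $t=t'+y/N$, and $\mathrm X$ is the position at time $t$ of the characteristic issued from $(x,v)$ at time $t'$.

The phase $\varphi$ is the mean of $(v-u_*)\cdot\na\Theta$ along this characteristic. Its derivatives in $(x,v)$ grow at most linearly in $v$, and $\na_v\varphi=e_1+O(T)$. Integrating by parts in $v_1$, we see that the inner integral is $O(\jb y^{-2})$ in $C^1_x$, uniformly in $N$ and $t'$. By dominated convergence, $a_N\to aZ_+[h]$ in $L^2_TC^1_x$. Since $\nr{e^{-iN\Theta}w}_{H^{1/2}}\lesssim N^{1/2}\nr w_{C^1}$, the first identity follows. The second is proved in the same way, with $t=t'-y/N$.

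\emph{Step 3: the perturbed solutions.} Choose $\sigma_1>(d+3)/2$ strictly between $\sigma$ and $s-1/2$. Take $\delta$ such that $\sigma_0<\min(\sigma,\sigma_1)$ and $s_0<s$. We consider the data $U^\ini_N=U_*^\ini+N^{-\sigma_1}W^\ini_N$, where
\begin{align*}
W_N^\ini&=\big(0,\ N^{-1/2}\cos(Nx_1),\ 0\big)&&\text{if }s<\sigma+1/2,\\
W_N^\ini&=\Big(\int_0^T\sU(0,t')\big(N^{1/2}\cos(N\Theta)h_0\big)dt',\ 0,\ 0\Big)&&\text{if }s>\sigma+1/2 .
\end{align*}
Here $0\leq h_0\in C_c^\infty(\R^d_v)$ is positive on the range of $u_*$, so that $Z[h_0]>0$.

We have $\nr{W^\ini_N}_{X^q}\lesssim N^q$ for $0\leq q\leq\sigma_1$, uniformly for small $T$. This is clear in the first case. In the second case the kinetic component is $\sU(0,T)\tilde g(T)$, where $\cT_{E_*}\tilde g=N^{1/2}\cos(N\Theta)h_0$ and $\tilde g(0)=0$. The derivatives of order $j$ of this source are $O(N^j)$ in $\sF_r$. The bound follows from Proposition \ref{smooth}, applied to $\tilde g$ and its derivatives, and from interpolation. This kinetic component is also $O(N^{1/2})$ pointwise and has a fixed compact support, so $f_N^\ini\geq0$ for large $N$.

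In both cases $U_N^\ini\to U_*^\ini$ in $X^{\sigma,s}$ and in $X^{\sigma_0}$, and $U^\ini_N$ is bounded in $X^{\sigma_1}$. By Propositions \ref{exist} and \ref{stab}, the solutions $U_N$ exist on $[0,T]$, and they are smooth in $(x,v)$ by Theorem \ref{main}(4). Set
\[
(g_N,n_N,w_N)=N^{\sigma_1}(U_N-U_*),\qquad\phi_N=N^{\sigma_1}(P_N-P_*).
\]
The same propositions and interpolation give
\begin{equation}\label{WN}
\nr{(g_N,n_N,w_N)}_{\cX^q_T}+\nr{\phi_N}_{L^2_TH^{q+1/2}}\lesssim N^q,\qquad0\leq q\leq\sigma_1 .
\end{equation}
For large $N$ we have $U_N^\ini\in\cD_K$. By Theorem \ref{main}(1), $U_N$ is then $K$-bounded in the class $(\sigma,s)$. Hence
\begin{equation}\label{extra}
\nr{g_N}_{L^\infty_T\cH^\sigma_r}+\nr{n_N}_{L^\infty_TH^s}\lesssim N^{\sigma_1}.
\end{equation}

We use \eqref{dphi} and \eqref{diff} with $U_1=U_N$ and $U_2=U_*$. The kinetic equation can be written
\[
\cT_{E_*}g_N=(\na\phi_N-w_N)\cdot\na_vf_*+S_N,\qquad S_N=N^{-\sigma_1}(\na\phi_N-w_N)\cdot\na_vg_N .
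\]
By \eqref{WN} with $q=s_0+1/2$ and $q=1$, we have $\nr{S_N}_{L^1_TL^2_r}\lesssim N^{s_0+3/2-\sigma_1}\to0$. By Proposition \ref{smooth}, $S_N$ does not contribute to the amplitudes of the densities below. Write $[\,\cdot\,]$ for $[\,\cdot\,]_{1/2}$. From \eqref{dphi}, Duhamel's formula and \eqref{resp}, we get
\begin{equation}\label{ampl}
[\phi]=c_*[\rho_g]+b_*[n],\qquad[\rho_g]=i\na\Theta\cdot Z_+[\na_vf_*]\,[\phi]+\begin{cases}0&\text{if }s<\sigma+1/2,\\ \frac12Z[h_0]&\text{if }s>\sigma+1/2.\end{cases}
\end{equation}

\emph{Step 4: the case $s<\sigma+1/2$.} Here $\sigma_1<\sigma$. Since $g_N(0)=0$,
\[
\sU(t,T)g_N(T)=\int_0^T\sU(t,t')\big((\na\phi_N-w_N)\cdot\na_vf_*+S_N\big)\,dt' .
\]
By \eqref{extra} and Corollary \ref{given}, the density of the left-hand side is $o(N^\sigma)$ in $L^2_TH^{\sigma+1/2}$. Its amplitude therefore vanishes, and \eqref{resp} gives $\na\Theta\cdot Z[\na_vf_*]\,[\phi]=0$. By \eqref{nondeg}, $[\phi]=0$ for $t>0$ and $x$ small. By \eqref{ampl}, $[\rho_g]$ and $[n]$ also vanish there.

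Take a smooth $\chi$ supported near $x=0$ with $\int\chi=1$, and let $y_N(t)=N^{1/2}\int n_Ne^{-iN\Theta}\chi\,dx$. The mass equation in \eqref{diff} gives
\[
y_N'=N^{1/2}\int\big(n_Nu_*\cdot\na\chi-\chi\dv(m_Nw_N)\big)e^{-iN\Theta}dx,
\]
which is bounded in $L^2(0,T)$ by \eqref{WN}. Moreover $y_N(0)\to1/2$. So a subsequence of $y_N$ converges uniformly to a continuous function equal to $1/2$ at $t=0$. This contradicts the vanishing of $[n]$.

\emph{Step 5: the case $s>\sigma+1/2$.} Here $\sigma_1<s-1/2$, so \eqref{extra} gives $[n]=0$. By \eqref{WN}, $(m_N-m_*)w_N\to0$ in $L^2_TH^{3/2}$. Taking the amplitude $[\,\cdot\,]_{1/2}$ of the mass equation, we find $\na\Theta\cdot[w]_{3/2}=0$.

Now take the amplitude $[\,\cdot\,]_{-1/2}$ of the third equation in \eqref{diff}. By \eqref{dphi}, only the viscous and pressure terms remain, and
\[
|\na\Theta|^2[w]_{3/2}+\big(\na\Theta\cdot[w]_{3/2}\big)\na\Theta=-i\alpha_*\na\Theta\,[\phi].
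\]
The scalar product with $\na\Theta$ gives $[\phi]=0$. The first identity in \eqref{ampl} then yields $[\rho_g]=0$, while the second yields $[\rho_g]=\frac12Z[h_0]>0$. This is a contradiction.
\end{proof}

\subsection{Conclusion}
If $\sigma\leq(d+3)/2$, the closed sets $\cD_K$ have empty interior by Proposition \ref{unstable} and Lemma \ref{dense}. If $\sigma>(d+3)/2$ and $s\neq\sigma+1/2$, the same holds by Proposition \ref{shift}. This proves part (2) of Theorem \ref{sharp}.

Let finally $\sigma>(d+3)/2$ and $s=\sigma+1/2$. The set $\cS^\sigma$ is open, and it is contained in $\cD$ by Theorem \ref{main}. By Lemma \ref{dense} its complement is $\overline\cU$. By Proposition \ref{unstable}, $\cD_K\setminus\cS^\sigma$ lies in the boundary of $\cD_K$, which is nowhere dense. So $\cD\setminus\cS^\sigma$ is meagre. If an open subset of $\cD$ met $\overline\cU$, its intersection with $\cU$ would be a nonempty open meagre set, contrary to Baire's theorem. Hence $\cS^\sigma$ is the interior of $\cD$. \qed

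\end{document}
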